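\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\bh}{\mathbf h}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Generic growth of the critical norm]{Generic growth of the critical Sobolev norm for the cubic Schr\"odinger equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger (NLS) equation on the square torus $\T^d$ in the scale-invariant space $H^{d/2-1}$. For $d=2$ and $d=4$ this norm is tied to a conservation law. We prove that in every other dimension $d\ge3$, and for both signs of the nonlinearity, the data which give global bounded solutions form a meager set. For the defocusing equation on $\T^3$, a generic datum in $H^{1/2}$ gives a global solution with unbounded norm. For $d\ge5$ the exponent lies above the energy, and we obtain a generic forward cascade, with finite time blow-up as the only alternative. The proof rests on the \emph{continuous resonant} (CR) equation of Buckmaster, Germain, Hani and Shatah. At critical regularity, the number of resonances given by the circle method makes its time-scale independent of the frequency. We construct cascades for (CR) and superpose them on an arbitrary solution of (NLS).
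\end{abstract}

\maketitle

\section{Introduction}

\subsection{Energy cascades on the torus}
A central problem for dispersive equations on compact domains is to understand how a typical solution spreads among frequencies over long times. We address it for
\begin{equation}\label{NLS}\tag{NLS}
\boxed{\;i\partial_tu+\Delta u=\mu|u|^2u,\qquad x\in\T^d=(\R/2\pi\Z)^d,\quad\mu=\pm1.\;}
\end{equation}
Bourgain \cite{B00} asked whether a solution can be unbounded in $H^s$ for some $s>1$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained arbitrarily large finite growth from small data, and Guardia and Kaloshin \cite{GK} bounded the time this takes. For $0<s<1$ the same instability is known near plane waves \cite{Hani} and near finite gap tori \cite{GHHMP}. Unbounded orbits were found on $\R\times\T^2$ in \cite{HPTV}. Very recently Chen \cite{Chen} found them on $\T^2$, hence on $\T^d$ for all $d\ge2$, for every $s>1$.

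These solutions are carefully designed. Whether growth is \emph{generic} is a further question, raised in \cite{CKSTT}. Hani \cite{Hani} stated the expectation that unbounded orbits are abundant for all $s>0$, $s\neq1$. He observed that, by Baire's theorem, it is enough to produce large growth near a dense set of data, and he carried this out within a closed subset of $H^s$ for certain truncations of the nonlinearity. Generic growth is known for the integrable Szeg\H o equation \cite{GG}. To our knowledge it has not been published for \eqref{NLS} on any torus, in any Sobolev space.

\subsection{The critical norm and two time-scales}
We work at the scale-invariant regularity
\[
s_c=\frac d2-1 .
\]
For $d\ge3$ the equation is locally well-posed in $H^{s_c}(\T^d)$; see \cite{HTT,Wang,KV,Lee,KK}. On $\R^d$, data which are small in the critical space stay small forever. For large defocusing solutions, an a priori bound on the critical norm implies global existence on $\R^3$ \cite{KM}, on $\R^d$ with $d\ge5$ \cite{KV10}, and on $\T^3$ \cite{SZ}. Such a bound comes from the mass when $d=2$ and from the energy when $d=4$. We shall see that in the remaining dimensions it fails for generic data on the torus.

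To prove this, one has to perturb an unknown solution $v$ by a small wave at a high frequency $N$, and make that wave grow. Two time-scales compete.

\underline{The decoupling time-scale}: the wave forces $v$ by a negative power of $N$. Since $v$ may be exponentially unstable, this forcing can be neglected only for times $O(\log N)$.

\underline{The transfer time-scale}: the mechanism of \cite{CKSTT} uses a bounded number of modes. If their $H^s$ norm is $\epsilon$, it needs a time of order $\epsilon^{-2}N^{2s}$.

The second is far longer than the first, which explains why earlier work perturbs only explicit solutions. We are led to ask:

\smallskip
\emph{Can a small perturbation at frequency $N$ complete a cascade in a time which does not depend on $N$?}

\subsection{The resonant time-scale and outline of the argument}
The answer comes from the work of Buckmaster, Germain, Hani and Shatah \cite{BGHS}, which follows that of Faou, Germain and Hani \cite{FGH} in dimension two. Consider Fourier coefficients $\epsilon N^{1-d}g(k/N)$, with $g$ smooth. The critical norm is then of order $\epsilon$. The circle method shows that, for $d\ge3$, each mode takes part in about $N^{2d-2}$ resonances, and that these are equidistributed. The powers of $N$ cancel exactly. On the time-scale $\epsilon^{-2}$, the envelope $g$ should therefore follow
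\begin{equation}\label{CR}\tag{CR}
\boxed{\;i\partial_\tau g=\mu\,\cT(g,g,g),\qquad\xi\in\R^d,\;}
\end{equation}
where
\[
\cT(f_1,f_2,f_3)(\xi)=\int_{\R^{2d}}\delta_\R(z_1\cdot z_2)\,f_1(\xi+z_1)\,\overline{f_2}(\xi+z_1+z_2)\,f_3(\xi+z_2)\,dz_1\,dz_2 .
\]
We make use of this in three steps.

{\it 1)} We construct solutions of \eqref{CR} with arbitrarily large growth (Section \ref{sec:CR}). They are sums of wave packets which are wide in $d-1$ directions. The slow dispersion in the last direction produces a logarithm, whose coefficient is a resonant system on $\Z^2$. This idea comes from modified scattering on $\R\times\T^2$ \cite{HPTV} and from multiphase geometric optics \cite{CDS}. Here the self-interaction of each packet cancels, and on the frequency set of \cite{CKSTT} one is left with the Volterra lattice.

{\it 2)} We transfer these solutions to \eqref{NLS}, with $\epsilon$ fixed and $N\to\infty$ (Section \ref{sec:bubble}). The normal forms of \cite{BGHS} require $\epsilon\le N^{-\gamma}$. We use the time-$2\pi$ map instead, together with the lattice asymptotics of \cite{BGHS}.

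{\it 3)} We show that such a wave crosses any given solution, changing only by a phase (Section \ref{sec:proof}). This separation of scales is in the spirit of \cite{IP}, but here the wave refocuses many times. Adding many waves, one after the other, makes the norm large.

\subsection{Main results}
We write $T_+(u_0)$ for the forward lifespan of the solution with datum $u_0$. The class of solutions is recalled in Section \ref{sec:local}.

\begin{theorem}\label{th:generic}
Let $d=3$ or $d\ge5$, let $s=\frac d2-1$ and $\mu=\pm1$. There is a residual set $\mathcal G\subset H^s(\T^d)$ such that every $u_0\in\mathcal G$ satisfies either $T_+(u_0)<\infty$ or
\begin{equation}\label{eq:unbounded}
T_+(u_0)=\infty\quad\text{and}\quad\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty .
\end{equation}
If $d=3$ and $\mu=1$, one can choose $\mathcal G$ so that \eqref{eq:unbounded} holds for every $u_0\in\mathcal G$.
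\end{theorem}

This follows from the fact that every solution is strongly unstable, within a time which does not depend on the solution.

\begin{theorem}\label{th:instab}
Let $d,s,\mu$ be as above. For all $\delta,R>0$ there is a time $T$ with the following property. For every solution $v$ of \eqref{NLS} on $[0,T]$ there is a solution $u$ on $[0,T]$ with
\[
\|u(0)-v(0)\|_{H^s}<\delta,\qquad\|u(T)\|_{H^s}>R .
\]
\end{theorem}

The source of the growth is the next result, which adds cascades to the properties of \eqref{CR} studied in \cite{BGHS2}. The notation is explained below.

\begin{theorem}\label{th:CR}
Let $d\ge3$, $s>0$, $s\ne1$, and let $m\ge\max(2d,s)$ be an integer. For every $A\ge1$ there are $\tau_0>0$ and a solution $g\in C^2([0,\tau_0];\Sigma^m)$ of \eqref{CR} with $|g(0)|_s=1$ and $|g(\tau_0)|_s\ge A$.
\end{theorem}

We comment on the scope of Theorem \ref{th:generic}. The set $\mathcal G$ is dense, so it contains arbitrarily small data. Dimension four must be excluded, by conservation of energy. For $d=3$ the cascade is a backward one, and even the existence of one unbounded orbit in $H^{1/2}$ appears to be new. For $d\ge5$ it is a forward cascade. In that case blow-up can occur even for defocusing equations \cite{CGSS}, and we do not decide which alternative is generic. Finally, we prove nothing for $s>s_c$, where the resonant time-scale becomes $\epsilon^{-2}N^{2(s-s_c)}$.

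\subsection*{Notations}
We write $u=\sum_k\widehat u(k)e^{ik\cdot x}$, $\|u\|_{H^s}^2=\sum\jb k^{2s}|\widehat u(k)|^2$ and $\cN(u)=|u|^2u$. The projection on frequencies in a set $\Gamma$ is $P_\Gamma$. A \emph{period} is an interval $[2\pi n,2\pi(n+1)]$. A \emph{slab} is a set $\{k\in\Z^d:|k\cdot\ell|\le H\}$ with $\ell\in\Z^d\setminus\{0\}$. For functions on $\R^d$,
\[
|f|_s=\big\||\xi|^sf\big\|_{L^2},\qquad\|f\|_{\Sigma^m}=\sum_{|\alpha|+|\beta|\le m}\|\xi^\alpha\partial^\beta f\|_{L^2}.
\]
The spaces $\Sigma^m$ are invariant under partial Fourier transforms, and the embedding $\Sigma^{m+1}\subset\Sigma^m$ is compact. We abbreviate $\cT(f)=\cT(f,f,f)$. Except in Section \ref{sec:CR}, $s=\frac d2-1$, with $d=3$ or $d\ge5$.

\section{Critical estimates on the torus}\label{sec:local}

The methods of this section are standard \cite{HTT,KV}. We give proofs because we need the estimates in a particular form.

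\subsection{The spaces $Y^\gamma$}
For a compact interval $I$, let
\[
\|b\|_{V^2(I)}=\sup_I|b|+\sup_{t_0<\dots<t_n}\Big(\sum_j|b(t_{j+1})-b(t_j)|^2\Big)^{1/2}.
\]
The \emph{profile} of $u$ is $a_k(t)=e^{it|k|^2}\widehat u(t,k)$, and
\[
\|u\|_{Y^\gamma(I)}^2=\sum_k\jb k^{2\gamma}\|a_k\|_{V^2(I)}^2 .
\]
This norm controls $L^\infty_tH^\gamma$. Multiplication by a function $\psi(t)$ has norm $\lesssim\sup|\psi|+\int_I|\psi'|$, both on $V^2$ and on $Y^\gamma$. If $u\in Y^\gamma$, then $P_{|k|\le K}u\to u$ in $Y^\gamma$ as $K\to\infty$. Set $\cI F(t)=\int_{\min I}^te^{i(t-t')\Delta}F(t')\,dt'$.

We quote two facts, valid for $|I|\le2\pi$. The first is the duality bound of \cite[Section 2]{HTT},
\begin{equation}\label{eq:dual}
\|\cI F\|_{Y^s(I)}\lesssim\sup_{\|h\|_{Y^{-s}(I)}\le1}\Big|\int_{I\times\T^d}F\,\overline h\,\Big| .
\end{equation}
The second is the Strichartz estimate of Bourgain and Demeter \cite{BD}, in the scale-invariant form of Killip and Visan \cite{KV}. For any cube $C$ of side $M\ge1$ and any $p>\frac{2(d+2)}d$,
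\begin{equation}\label{eq:str}
\|P_Cu\|_{L^p(I\times\T^d)}\lesssim M^{\theta(p)}\|P_Cu\|_{Y^0(I)},\qquad\theta(p)=\frac d2-\frac{d+2}p .
\end{equation}

\subsection{Multilinear estimates}
Fix $p<4$ slightly larger than $\max(3,\frac{2(d+2)}d)$, so that $\beta:=3\theta(p)<s$. Define $r\in(4,\infty)$ by $\frac3p+\frac1r=1$. Then $\theta(r)=2s-\beta$. Fix also $s'\in(\beta,s)$.

\begin{lemma}\label{lem:tri}
Let $|I|\le2\pi$, $\ell\in\Z^d$ and $\psi\in L^\infty(I)$. Then
\begin{align}
\|\cI(u_1u_2u_3)\|_{Y^s}&\lesssim\|u_1\|_{Y^s}\|u_2\|_{Y^s}\|u_3\|_{Y^s},\label{eq:tri}\\
\|\cI(\psi(t)e^{i\ell\cdot x}u_1u_2)\|_{Y^s}&\lesssim_\ell|I|^{\frac1r}\|\psi\|_\infty\big(\|u_1\|_{Y^s}\|u_2\|_{Y^{s'}}+\|u_1\|_{Y^{s'}}\|u_2\|_{Y^s}\big).\label{eq:bi}
\end{align}
Any of the factors $u_j$ on the left may be conjugated.
\end{lemma}

\begin{proof}
Test against $h\in Y^{-s}$ and decompose all functions dyadically. For a function measured in $Y^\gamma$, write the $Y^0$ norm of its piece at frequency $M$ as $M^{-\gamma}c_M$. Each function has its own sequence $c\in\ell^2$.

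For \eqref{eq:tri}, order the four frequencies as $M_1\ge\dots\ge M_4$. The integral vanishes unless $M_1\sim M_2$. Cut the two highest pieces into cubes of side $M_3$. A cube of one meets only $O(1)$ cubes of the other in the integral. Apply H\"older's inequality in $L^p\times L^p\times L^p\times L^r$, then \eqref{eq:str}, then Cauchy--Schwarz over the cubes. The integral is at most $M_3^\beta M_4^{2s-\beta}$ times the product of the $Y^0$ norms, up to a constant. Whichever position $h$ occupies, this is
\[
\lesssim(M_4/M_3)^{s-\beta}\,c_{M_1}c_{M_2}c_{M_3}c_{M_4},
\]
which is summed by Cauchy--Schwarz.

For \eqref{eq:bi} there are three frequencies $M_1\ge M_2\ge M_3$, with $M_1\sim_\ell M_2$. Use the same cubes and place $\psi e^{i\ell\cdot x}$ in $L^r$. Measure in $Y^{s'}$ whichever of $u_1,u_2$ has the lower frequency. The resulting bound is $|I|^{1/r}\|\psi\|_\infty M_3^{\beta-s'}c_{M_1}c_{M_2}c_{M_3}$, which is again summable.
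\end{proof}

By subdivision, both estimates hold on $[0,T]$ with constants depending on $T$.

\subsection{Stability}
A \emph{solution} on $I$ is a function in $C(I;H^s)\cap Y^s(I)$ which satisfies Duhamel's formula. Since $H^s\subset L^3$, the Fourier coefficients of a solution are $C^1$ in time. The contraction in the next proof also gives, in the usual way, local existence and uniqueness in this class. This defines $T_+$.

\begin{lemma}\label{lem:stab}
There is $\eta_0=\eta_0(d)>0$ with the following property. Let $v$ be a solution on $[0,T]$, let $t_*>0$, and let $z_N\in C([0,T];H^s)$ satisfy $\|z_N\|_{Y^s(I)}\le\eta_0$ whenever $|I|\le t_*$. Suppose that $U_N=v+z_N$ obeys
\[
U_N=e^{it\Delta}\phi_N-i\mu\,\cI\cN(U_N)+\rho_N,\qquad\|\rho_N\|_{Y^s([0,T])}\to0 .
\]
Then for large $N$ the solution $u_N$ with datum $\phi_N$ exists on $[0,T]$, and $\|u_N-U_N\|_{Y^s([0,T])}\to0$.
\end{lemma}

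\begin{proof}
Write $v=v'+v''$, where $v'$ is a trigonometric polynomial in $x$ and $\|v''\|_{Y^s}\le\eta_0$. On an interval $I=[t_0,t_1]$, the difference $e=u_N-U_N$ must solve
\[
e=e^{i(t-t_0)\Delta}\big(e(t_0)+\rho_N(t_0)\big)-\rho_N-i\mu\,\cI\big(\cN(U_N+e)-\cN(U_N)\big).
\]
Use \eqref{eq:bi} for the terms which contain $v'$, and \eqref{eq:tri} for the others. If $|I|\le\min(t_*,2\pi)$, the right side has Lipschitz constant at most $C\eta_0^2+C(v')|I|^{1/r}$ on the ball of radius $\eta_0$ in $Y^s(I)$. This is at most $\frac12$ if $\eta_0$ and then $|I|$ are small, independently of $N$. Hence $e$ exists on $I$ and
\[
\|e\|_{Y^s(I)}\lesssim\|e(t_0)\|_{H^s}+\|\rho_N\|_{Y^s(I)},
\]
provided the right side is small. Finitely many such intervals cover $[0,T]$.
\end{proof}

Taking $z_N=0$, we see that $\{T_+>T\}$ is open in $H^s$ and that $u_0\mapsto u(T)$ is continuous on it.

\section{Cascades for the continuous resonant equation}\label{sec:CR}

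This section contains the proof of Theorem \ref{th:CR}. Complex conjugation changes the sign in \eqref{CR}, so we take $\mu=1$.

\subsection{Flat wave packets}
Let $E_tf(x)=\int e^{ix\cdot\xi-it|\xi|^2}f(\xi)\,d\xi$. Since $\delta_\R(c)=\frac1\pi\int e^{2itc}\,dt$, we have
\begin{equation}\label{eq:time}
\cT(f_1,f_2,f_3)=\frac1\pi\int_\R E_t^{-1}\big(E_tf_1\,\overline{E_tf_2}\,E_tf_3\big)\,dt .
\end{equation}
Write $\xi=(\xi',\lambda)\in\R^{d-1}\times\R$, and regard $\Z^2$ as a subset of $\R^{d-1}$. For $L\ge2$, $n\in\Z^2$ and a function $h(y,\lambda)$, define
\[
S_nh(\xi',\lambda)=L^{d-1}h\big(L(\xi'-n),\lambda\big).
\]
Given $\mathbf n=(n_1,n_2,n_3)$, put $n=n_1-n_2+n_3$, $q_1=n_1-n$ and $q_2=n_3-n$. A change of variables gives
\[
\cT(S_{n_1}h_1,S_{n_2}h_2,S_{n_3}h_3)=(\log L)\,S_n\cT^L_{\mathbf n}(h_1,h_2,h_3),
\]
where
\begin{equation}\label{eq:TL}
\cT^L_{\mathbf n}(h_1,h_2,h_3)(y,\lambda)=\frac1{\log L}\int\delta_\R\big(\alpha_1\alpha_2+c_L\big)\,G\;d\alpha_1\,d\alpha_2\,dy_1\,dy_2,
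\end{equation}
\begin{align*}
c_L&=(q_1+y_1/L)\cdot(q_2+y_2/L),\\
G&=h_1(y+y_1,\lambda+\alpha_1)\,\overline{h_2}(y+y_1+y_2,\lambda+\alpha_1+\alpha_2)\,h_3(y+y_2,\lambda+\alpha_2).
\end{align*}

\begin{lemma}\label{lem:alg}
For $m\ge2d$, uniformly in $L$ and $\mathbf n$,
\[
\|\cT^L_{\mathbf n}(h_1,h_2,h_3)\|_{\Sigma^m}\lesssim_m\|h_1\|_{\Sigma^m}\|h_2\|_{\Sigma^m}\|h_3\|_{\Sigma^m}.
\]
\end{lemma}

\begin{proof}
Up to a phase, a translation and a dilation, $E_tS_nh$ is the free evolution of $h$ for time $t/L^2$ in the first $d-1$ variables and for time $t$ in the last one. Apply the dispersive estimate to each group of variables whose time exceeds $1$. The $L^1$ norms of $h$ and of its partial Fourier transforms are $O(\|h\|_{\Sigma^d})$, so
\[
\|E_tS_nh\|_{L^\infty}\lesssim\jb t^{-\frac12}\jb{t/L^2}^{-\frac{d-1}2}\|h\|_{\Sigma^d}.
\]
The square of this time factor has integral $O(\log L)$. All the operators $S_n$ multiply $L^2$ norms by the same constant. Thus \eqref{eq:time} gives, for each $j$,
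\[
\|\cT^L_{\mathbf n}(h_1,h_2,h_3)\|_{L^2}\lesssim\|h_j\|_{L^2}\prod_{i\ne j}\|h_i\|_{\Sigma^d}.
\]
By \eqref{eq:TL}, derivatives in $(y,\lambda)$ obey the Leibniz rule. So do multiplications by the coordinates, with a minus sign on $h_2$, because $y=(y+y_1)-(y+y_1+y_2)+(y+y_2)$ and likewise for $\lambda$. After distributing $m$ such operators, place in $L^2$ the factor which received the most. Each of the others received at most $m/2\le m-d$.
\end{proof}

Let $\mathcal E$ be the Banach space of sequences $\bh=(h_n)_{n\in\Z^2}$ with norm $\sum_n\jb n^m\|h_n\|_{\Sigma^m}$. Define
\[
\mathbf S\bh=\sum_nS_nh_n,\qquad\mathbf T^L(\bh)_n=\sum_{n_1-n_2+n_3=n}\cT^L_{\mathbf n}(h_{n_1},h_{n_2},h_{n_3}).
\]
By Lemma \ref{lem:alg}, $\mathbf T^L$ is a bounded cubic map on $\mathcal E$, uniformly in $L$. For each $L$, the operator $\mathbf S$ is bounded from $\mathcal E$ to $\Sigma^m$. Consequently, if
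\begin{equation}\label{eq:hL}
i\partial_\sigma\bh=\mathbf T^L(\bh),
\end{equation}
then $g(\tau)=\mathbf S\bh(\tau\log L)$ solves \eqref{CR} and is smooth in $\tau$ with values in $\Sigma^m$.

\subsection{Asymptotics of $\cT^L_{\mathbf n}$}
Let $\check h(X,\lambda)=\int e^{iy\cdot X}h(y,\lambda)\,dy$, and set
\[
\nu(\mathbf n)=\begin{cases}0&\text{if }q_1\cdot q_2\ne0,\\ 1&\text{if }q_1\cdot q_2=0\text{ and }(q_1,q_2)\ne(0,0),\\ 2&\text{if }q_1=q_2=0.\end{cases}
\]

\begin{lemma}\label{lem:log}
For Schwartz functions $h_j$, the function $\cT^L_{\mathbf n}(h_1,h_2,h_3)$ converges in $\Sigma^m$, as $L\to\infty$, to the function $h$ given by
\[
\check h=2\nu(\mathbf n)\,\check h_1\overline{\check h_2}\,\check h_3 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:alg} the family is bounded in $\Sigma^{m+1}$. It is therefore enough to prove pointwise convergence, and we fix $(y,\lambda)$.

Suppose that $|F(\alpha)|+|\nabla F(\alpha)|\le B\jb\alpha^{-1}$ on $\R^2$. For $c\ne0$ we claim that
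\begin{equation}\label{eq:hyp}
\int\delta_\R(\alpha_1\alpha_2+c)F\,d\alpha=2F(0)\log_+\frac1{|c|}+O(B).
\end{equation}
Indeed, the measure on the hyperbola is $d\alpha_1/|\alpha_1|=d\alpha_2/|\alpha_2|$. The parts where $|\alpha_1|\ge1$ or $|\alpha_2|\ge1$ contribute $O(B)$. What remains is $|c|<|\alpha_1|<1$. There $F=F(0)+O\big(B|\alpha_1|+B|c|/|\alpha_1|\big)$, and \eqref{eq:hyp} follows by integration.

We apply this to $G$, with $B\lesssim\jb{(y_1,y_2)}^{-2d}$. Write $c_L=L^{-\nu}Q_L(y_1,y_2)$. By the definition of $\nu$, the polynomial $Q_L$ has degree two and its largest coefficient is bounded above and below, uniformly in $L$. Moreover,
\[
\Big|\log_+\frac1{|c_L|}-\nu\log L\Big|\le\big|\log|Q_L|\big| .
\]
If $Q$ has degree at most two and its largest coefficient has modulus $1$, then $\log|Q|$ has bounded $L^1$ norm on the unit cube, by the Remez inequality. Translation by $j$ changes the largest coefficient by at most a factor $C\jb j^2$ in either direction. Hence $\int B\,|\log|Q_L||\,dy_1\,dy_2=O(1)$, and
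\[
\cT^L_{\mathbf n}(h_1,h_2,h_3)(y,\lambda)=2\nu\int G|_{\alpha=0}\,dy_1\,dy_2+O\Big(\frac1{\log L}\Big).
\]
The last integral is a convolution in $y$, which becomes the stated product in $X$.
\end{proof}

The formal limit of \eqref{eq:hL} is thus an ordinary differential equation for $b_n=\check h_n(X,\lambda)$ at each point $(X,\lambda)$. The terms with $q_1=0$ and those with $q_2=0$ have exactly one triple in common, and that triple has weight $\nu=2$. We obtain
\begin{equation}\label{eq:limit}
i\partial_\sigma b_n=4\Big(\sum_{n'}|b_{n'}|^2\Big)b_n+2\sum_{\substack{n_1-n_2+n_3=n\\ q_1\cdot q_2=0,\ q_1,q_2\ne0}}b_{n_1}\overline{b_{n_2}}b_{n_3}.
\end{equation}
The last sum runs over the rectangles in which $n_2$ is opposite to $n$. Unlike the usual resonant system on $\Z^2$, this one has no separate term $-|b_n|^2b_n$.

\subsection{The limiting system}
We borrow the following frequency set.

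\begin{lemma}[\cite{CKSTT,Hani}]\label{lem:set}
Let $s>0$, $s\ne1$ and $\kappa_0>0$. There is a finite set $\Lambda\subset\Z^2\setminus\{0\}$, which is a disjoint union $\Lambda_1\cup\dots\cup\Lambda_J$, such that:
\begin{itemize}
\item[(i)] If three vertices of a rectangle lie in $\Lambda$, so does the fourth.
\item[(ii)] Every rectangle in $\Lambda$ has two opposite vertices (the parents) in some $\Lambda_j$, and the other two (the children) in $\Lambda_{j+1}$. Each point of $\Lambda_j$ is a parent in exactly one rectangle if $j<J$, and a child in exactly one if $j>1$.
\item[(iii)] The numbers $D_j=\sum_{n\in\Lambda_j}|n|^{2s}$ satisfy $\min_jD_j\le\kappa_0\max_jD_j$.
\end{itemize}
\end{lemma}

For $s>1$ this is \cite[Proposition 2.1]{CKSTT}. The set built there is a dilate of an arbitrarily small perturbation of a configuration for which $D_j$ is proportional to $2^{(s-1)j}$. It therefore serves for $0<s<1$ as well, and it is used in that range in \cite{Hani,GHHMP}.

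Take $b_n=b_j$ for $n\in\Lambda_j$, and $b_n=0$ outside $\Lambda$. By (i) and (ii), equation \eqref{eq:limit} becomes
\[
i\partial_\sigma b_j=4Mb_j+4\overline{b_j}\,(b_{j-1}^2+b_{j+1}^2),\qquad M=\sum_n|b_n|^2,\quad b_0=b_{J+1}=0 .
\]
It is solved by $b_j=\exp\big(-4i\int_0^\sigma M-\frac{i\pi j}4\big)\sqrt{x_j}$ whenever
\begin{equation}\label{eq:volterra}
\partial_\sigma x_j=8x_j(x_{j-1}-x_{j+1}).
\end{equation}
This is the Volterra lattice. We need a simple case of Moser's description of its asymptotics \cite{Moser}.

\begin{lemma}\label{lem:volterra}
Let $j_-<j_+$ and $0<\kappa\le\frac14$. Equation \eqref{eq:volterra} has a global solution which is positive for $j_-\le j\le j_+$, vanishes for other $j$, and satisfies
\[
\sum_jx_j=1,\qquad x_{j_-}(0)>1-\kappa,\qquad\lim_{\sigma\to\infty}x_{j_+}(\sigma)>1-\kappa .
\]
\end{lemma}

\begin{proof}
The quantities $I_1=\sum x_j$ and $I_2=\sum(x_j^2+2x_jx_{j+1})$ are conserved, and so is positivity. Choose data which are positive on $[j_-,j_+]$ and zero elsewhere, with $I_1=1$ and $I_2>1-\kappa$. Since $\partial_\sigma\sum jx_j=8\sum x_jx_{j+1}$, the products $x_jx_{j+1}$ are integrable on $\R$. Therefore $x$ has limits $x^\pm$ at $\pm\infty$, and $x_j^\pm x_{j+1}^\pm=0$. It follows that $\sum(x_j^\pm)^2>1-\kappa$, so each limit has one entry larger than $1-\kappa$.

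Let $j$ be the position of this entry in $x^+$. If $j<j_+$, then $\partial_\sigma\log x_{j+1}\to8(x_j^+-x_{j+2}^+)>0$, which is impossible for a bounded function. So $j=j_+$. In the same way, the large entry of $x^-$ is at $j_-$. A translation in time finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:CR}}
Take $\Lambda$ from Lemma \ref{lem:set}, with $\kappa_0\le\frac14$. Let $D_j$ be smallest at $j_-$ and largest at $j_+$, and put $\kappa=D_{j_-}/D_{j_+}\le\kappa_0$. Reversing the labels if necessary, we may assume $j_-<j_+$. Let $x$ be given by Lemma \ref{lem:volterra}, and let $b$ be the corresponding solution of \eqref{eq:limit}.

Fix a real $\varphi\in C_c^\infty(\R^{d-1}\times(-1,1))$ with $\int\varphi^2=(2\pi)^{d-1}$. Define $\bh(\sigma)$ by
\[
\check h_n(\sigma;X,\lambda)=\varphi(X,\lambda)\,b_n\big(\varphi(X,\lambda)^2\sigma\big).
\]
This is a finite family of Schwartz functions, and it solves \eqref{eq:limit} at each $(X,\lambda)$. By Plancherel's theorem,
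\[
D(\sigma):=\sum_n|n|^{2s}\|h_n(\sigma)\|_{L^2}^2=(2\pi)^{1-d}\sum_jD_j\int\varphi^2\,x_j(\varphi^2\sigma)\,dX\,d\lambda .
\]
Thus $D(0)\le D_{j_-}+\kappa D_{j_+}=2D_{j_-}$. By dominated convergence, there is $\sigma_0>0$ with $D(\sigma_0)\ge\frac12D_{j_+}$.

Lemmas \ref{lem:alg} and \ref{lem:log}, with dominated convergence, show that
\[
i\partial_\sigma\bh-\mathbf T^L(\bh)\to0\quad\text{in }L^1([0,\sigma_0];\mathcal E).
\]
The maps $\mathbf T^L$ are Lipschitz on bounded sets, uniformly in $L$. By Gronwall's inequality, the solution $\bh^L$ of \eqref{eq:hL} with datum $\bh(0)$ exists on $[0,\sigma_0]$ for large $L$, and converges to $\bh$ in $C([0,\sigma_0];\mathcal E)$.

Since $m\ge s$, we have $|\mathbf S\mathbf f|_s\lesssim L^{(d-1)/2}\|\mathbf f\|_{\mathcal E}$ uniformly in $L$. The finitely many packets $S_nh_n$ become orthogonal as $L\to\infty$. Hence
\[
L^{1-d}\,|\mathbf S\bh^L(\sigma)|_s^2\longrightarrow\sum_n\int(|n|^2+\lambda^2)^s|h_n(\sigma)|^2\,dy\,d\lambda .
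\]
Here $|\lambda|\le1\le|n|$, so the limit lies between $D(\sigma)$ and $2^sD(\sigma)$. For large $L$, the solution $g(\tau)=\mathbf S\bh^L(\tau\log L)$ of \eqref{CR} and the time $\tau_0=\sigma_0/\log L$ satisfy
\[
|g(\tau_0)|_s^2\ge2^{-s-3}\kappa_0^{-1}|g(0)|_s^2 .
\]
It remains to take $\kappa_0$ small and to normalize $g$ by the symmetry $g\mapsto cg(c^2\tau)$. \qed

\section{Concentrated solutions of (NLS)}\label{sec:bubble}

We return to $s=\frac d2-1$, which is positive and different from $1$. The goal of this section is the following statement, in which $T$ does not depend on $N$.

\begin{proposition}\label{prop:bubble}
Let $A\ge1$ and $\eta>0$. There are $\epsilon\in(0,\eta)$, $T\in2\pi\mathbb N$, and solutions $w_N$ of \eqref{NLS} on $[0,T]$, defined for all large $N$, such that:
\begin{itemize}
\item[(i)] $\|w_N(0)\|_{H^s}\to\epsilon$ and $\liminf_N\|w_N(T)\|_{H^s}\ge A\epsilon$.
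\item[(ii)] $\|w_N\|_{Y^s(I)}\le\eta$ for every period $I\subset[0,T]$.
\item[(iii)] $\|P_\Gamma w_N\|_{Y^s([0,T])}\to0$ for every slab $\Gamma$.
\end{itemize}
\end{proposition}

\subsection{The resonant sum}
For $\phi\in H^s$, define $\mathcal R(\phi)=\frac1{2\pi}\int_0^{2\pi}e^{-it\Delta}\cN(e^{it\Delta}\phi)\,dt$, so that
\[
\widehat{\mathcal R(\phi)}(k)=\sum_{z_1\cdot z_2=0}\widehat\phi(k+z_1)\,\overline{\widehat\phi(k+z_1+z_2)}\,\widehat\phi(k+z_2).
\]
The arithmetic input is the following case of \cite[Theorem 5]{BGHS}, which is proved there by the circle method.

\begin{theorem}[\cite{BGHS}]\label{th:BGHS}
Let $d\ge3$ and $c_d=\zeta(d-1)/\zeta(d)$. Suppose that $|\partial^\alpha f(\xi)|\le\jb\xi^{-5d-2}$ for $|\alpha|\le3d+3$. Then for $N\ge2$ and $\xi\in N^{-1}\Z^d$,
\[
\Big|N^{2-2d}\!\!\sum_{\substack{z_1,z_2\in N^{-1}\Z^d\\ z_1\cdot z_2=0}}\!\!f(\xi+z_1)\overline f(\xi+z_1+z_2)f(\xi+z_2)-c_d\cT(f)(\xi)\Big|\lesssim\frac{\log N}N\jb\xi^{-4d}.
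\]
\end{theorem}

By Sobolev embedding the hypothesis holds, up to a constant, for $f\in\Sigma^{12d}$. Let $\Pi_Nf$ be the function on $\T^d$ with Fourier coefficients $N^{1-d}f(k/N)$. Because $2s=d-2$,
\[
\|\Pi_Nf\|_{H^s}^2=N^{-d}\sum_k\big(N^{-2}+|k/N|^2\big)^s|f(k/N)|^2 .
\]
Hence $\|\Pi_Nf\|_{H^s}\lesssim\sup\jb\xi^{4d}|f|$, and $\|\Pi_Nf\|_{H^s}\to|f|_s$ for $f\in\Sigma^{12d}$. Theorem \ref{th:BGHS} now reads
\begin{equation}\label{eq:sum}
\|\mathcal R(\Pi_Nf)-c_d\Pi_N\cT(f)\|_{H^s}\lesssim\frac{\log N}N\|f\|_{\Sigma^{12d}}^3 .
\end{equation}

\subsection{The period map}
By \eqref{eq:tri} and the contraction principle, small data $\phi,\phi'\in H^s$ give solutions $u,u'$ on $[0,2\pi]$ with
\begin{equation}\label{eq:small}
\|u\|_{Y^s}\lesssim\|\phi\|_{H^s},\qquad\|u-u'\|_{Y^s}\lesssim\|\phi-\phi'\|_{H^s},
\end{equation}
and $\|u-e^{it\Delta}\phi\|_{Y^s}\lesssim\|\phi\|_{H^s}^3$. Put $\Phi(\phi)=u(2\pi)$. Since $e^{2\pi i\Delta}$ is the identity, Duhamel's formula and \eqref{eq:tri} give
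\begin{align}
\|\Phi(\phi)-\phi+2\pi i\mu\mathcal R(\phi)\|_{H^s}&\lesssim\|\phi\|_{H^s}^5,\label{eq:euler}\\
\|\Phi(\phi)-\Phi(\phi')\|_{H^s}&\le\big(1+C\|\phi\|_{H^s}^2+C\|\phi'\|_{H^s}^2\big)\|\phi-\phi'\|_{H^s}.\label{eq:lip}
\end{align}
In view of \eqref{eq:sum}, the map $\Phi$ is a step of Euler's scheme for \eqref{CR}.

\subsection{Proof of Proposition \ref{prop:bubble}}
Take $g$ from Theorem \ref{th:CR}, with $m=12d$ and with $A+1$ in place of $A$. Implicit constants may depend on $g$, but not on $\epsilon$ or $N$. For a large integer $n_0$, set
\[
\tau_1=\frac{\tau_0}{n_0},\qquad\epsilon^2=\frac{\tau_1}{2\pi c_d},\qquad T=2\pi n_0,\qquad\phi_n=\epsilon\,\Pi_Ng(n\tau_1).
\]
Let $w_N$ be the solution with datum $\phi_0$.

\underline{Proof of (i) and (ii).} Assume that $N^{-1}\log N\le\epsilon^2$. Taylor's formula, \eqref{eq:sum} and \eqref{eq:euler} give, in $H^s$,
\begin{align*}
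\phi_{n+1}&=\phi_n-i\mu\tau_1\epsilon\,\Pi_N\cT(g(n\tau_1))+O(\epsilon^5)\\
&=\phi_n-2\pi i\mu\mathcal R(\phi_n)+O(\epsilon^5)=\Phi(\phi_n)+O(\epsilon^5).
\end{align*}
Let $e_n=\|w_N(2\pi n)-\phi_n\|_{H^s}$. As long as $e_n\le\epsilon$, the solution exists for one more period, and \eqref{eq:lip} yields
\[
e_{n+1}\le(1+C\epsilon^2)e_n+C\epsilon^5 .
\]
We have $e_0=0$, and $n_0\epsilon^2$ does not depend on $n_0$. By induction, $e_n\lesssim\epsilon^3$ for all $n\le n_0$ once $n_0$ is large. Then \eqref{eq:small} bounds $w_N$ by $C\epsilon$ in $Y^s$ on each period. Taking $n_0$ large gives (ii). It also gives (i), because $\|\phi_0\|_{H^s}\to\epsilon$ and $\lim_N\|\phi_{n_0}\|_{H^s}\ge(A+1)\epsilon$. From now on $n_0$ is fixed.

\underline{Proof of (iii).} Let $\mathbf e_j$ be a coordinate vector. The Galilean transform $e^{ix_j-it}w_N(t,x-2t\mathbf e_j)$ is again a solution, of size $O(\epsilon)$ on each period. Its profile is $a_{k-\mathbf e_j}$, where $a_k$ is the profile of $w_N$. Since $g(0)$ is smooth, the two data differ by $O(1/N)$ in $H^s$. Applying \eqref{eq:small} on each of the $n_0$ periods, we see that the two solutions differ by $o(1)$ in $Y^s([0,T])$.

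Put $m_k=\|a_k\|_{V^2([0,T])}$. By composing shifts, we obtain for each fixed $q\in\Z^d$
\begin{equation}\label{eq:shift}
\sum_k\jb k^{2s}m_k^2\le C_0,\qquad\sum_k\jb k^{2s}|m_{k+q}-m_k|^2\to0,
\end{equation}
with $C_0$ independent of $N$. For fixed $k$ and any $J$, the numbers $m_{k+n\mathbf e_1}$, $1\le n\le J$, all equal $m_k+o(1)$. Thus $J\limsup m_k^2\le C_0$, which means that $m_k\to0$.

Given a slab $\Gamma$, choose $q$ so that the sets $\Gamma+nq$, $n\in\Z$, are disjoint. For fixed $n$, we have $\jb k\le2\jb{k+nq}$ outside a finite set of $k$. Using \eqref{eq:shift}, and the pointwise convergence on that finite set, we find
\[
\sum_{k\in\Gamma}\jb k^{2s}m_k^2\le4^s\sum_{k\in\Gamma+nq}\jb k^{2s}m_k^2+o(1).
\]
Summing over $1\le n\le J$ gives $\limsup\|P_\Gamma w_N\|_{Y^s}^2\le4^sC_0/J$, and $J$ is arbitrary. \qed

\section{Superposition and proof of Theorems \ref{th:generic} and \ref{th:instab}}\label{sec:proof}

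It remains to place the solutions $w_N$ on top of an arbitrary solution. We do this first, and then deduce the two theorems.

\subsection{Superposition}
Non-resonant terms are handled by an elementary estimate.

\begin{lemma}\label{lem:osc}
For $\omega\in\R$, the function $F(t)=\int_0^te^{i\omega t'}b(t')\,dt'$ satisfies
\[
\|F\|_{V^2([0,T])}\lesssim_T\jb\omega^{-1/4}\|b\|_{V^2([0,T])}.
\]
\end{lemma}

\begin{proof}
Let $\|b\|_{V^2}=1$. The total variation of $F$ is at most $T$, which settles the case $|\omega|\le1$. Otherwise put $h=\pi/|\omega|$. Shifting the variable by $h$ changes the sign of the exponential, so
\[
2|F(t)|\le\int_0^{(T-h)_+}|b(t'+h)-b(t')|\,dt'+O(h).
\]
Grouping the points $t'$ into progressions of step $h$ shows that $\int|b(t'+h)-b(t')|^2\,dt'\le h$. Hence $\sup|F|\lesssim_Th^{1/2}$. Finally, the sum of the squares of the increments of $F$ is at most $2\sup|F|$ times its total variation.
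\end{proof}

\begin{proposition}\label{prop:super}
There is $\eta_*=\eta_*(d)>0$ with the following property. Let $w_N$ be solutions on $[0,T]$, $T\in2\pi\mathbb N$, which satisfy (ii) and (iii) of Proposition \ref{prop:bubble} with $\eta\le\eta_*$. Let $v$ be any solution on $[0,T]$, and put
\[
M(t)=\sum_k|\widehat v(t,k)|^2,\qquad z_N=\exp\Big(-2i\mu\int_0^tM\Big)\,w_N .
\]
Then for large $N$ the solution $u_N$ with datum $v(0)+w_N(0)$ exists on $[0,T]$, and
\[
\sup_{0\le t\le T}\|u_N(t)-v(t)-z_N(t)\|_{H^s}\to0 .
\]
\end{proposition}

\begin{proof}
Choose $t_*\le2\pi$ with $t_*\sup M\le1$. An interval of length at most $t_*$ is covered by two periods, and the phase varies on it by at most $2$. So $\|z_N\|_{Y^s(I)}\le C\eta_*$ on such intervals, with $C$ absolute. We choose $\eta_*$ so that $C\eta_*\le\eta_0$.

The sequence $z_N$ is bounded in $Y^s([0,T])$ and satisfies (iii). Every finite set lies in a slab and $s'<s$, so
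\begin{equation}\label{eq:weak}
\|z_N\|_{Y^{s'}([0,T])}\to0 .
\end{equation}
The function $U_N=v+z_N$ satisfies the equation of Lemma \ref{lem:stab}, with $\phi_N=v(0)+w_N(0)$ and $\rho_N=i\mu\,\cI F_N$, where
\[
F_N=2(|v|^2-M)z_N+v^2\overline{z_N}+2v|z_N|^2+\overline v\,z_N^2 .
\]
We must show that $\cI F_N\to0$ in $Y^s([0,T])$.

In the formula for $F_N$, replace $v$ by $v'=P_{|k|\le K}v$ and $M$ by the mean value $M'$ of $|v'|^2$, leaving $z_N$ unchanged. By \eqref{eq:tri} and Lemma \ref{lem:osc} with $\omega=0$, this changes $\cI F_N$ by $O(\|v-v'\|_{Y^s})$, uniformly in $N$. For the term $(M-M')z_N$ only $\sup|M-M'|$ is needed, since the total variation of the integral is bounded by it. The error tends to zero as $K\to\infty$, so we may fix $K$. We are left with finitely many terms of three kinds, in which $\psi\in C^1([0,T])$.

\underline{Terms quadratic in $z_N$.} These tend to zero by \eqref{eq:bi} and \eqref{eq:weak}.

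\underline{Terms $\psi(t)e^{i\ell\cdot x}z_N$.} Here $\ell\ne0$, because $|v'|^2-M'$ has mean zero. Let $a_k$ be the profile of $z_N$. The profile of the Duhamel integral at $k+\ell$ is
\[
\int_0^te^{i\omega t'}\psi(t')a_k(t')\,dt',\qquad\omega=2k\cdot\ell+|\ell|^2 .
\]
For each $H$, the set where $|\omega|\le H$ lies in a slab. Lemma \ref{lem:osc} and (iii) bound the $Y^s$ norm by $o(1)+O(H^{-1/4})$, and $H$ is arbitrary.

\underline{Terms $\psi(t)e^{i\ell\cdot x}\overline{z_N}$.} Now the output frequency is $\ell-k$ and $\omega=|\ell-k|^2+|k|^2$. The set where $|\omega|\le H$ is finite, and the same argument applies.

Thus $\rho_N\to0$, and Lemma \ref{lem:stab} concludes the proof.
\end{proof}

\subsection*{Proofs of Theorems \ref{th:generic} and \ref{th:instab}}

\underline{Proof of Theorem \ref{th:instab}.} Apply Proposition \ref{prop:bubble} with $A=1+2R/\delta$ and $\eta=\min(\eta_*,\delta/2)$. This gives $\epsilon$, $T$ and $w_N$, none of which depends on $v$. Since $\epsilon^2<\delta^2/4$, there is an integer $J$ with
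\[
\delta^2/4\le J\epsilon^2\le\delta^2/2 .
\]
Set $v_0=v$. Given a solution $v_{j-1}$ on $[0,T]$, let $v_j$ be the solution with datum $v_{j-1}(0)+w_N(0)$. By Proposition \ref{prop:super}, it exists on $[0,T]$ for large $N$. By \eqref{eq:weak}, $w_N(0)$ and $w_N(T)$ converge weakly to zero in $H^s$. Therefore, as $N\to\infty$ with $v_{j-1}$ fixed,
\begin{align*}
\|v_j(0)-v(0)\|_{H^s}^2&=\|v_{j-1}(0)-v(0)\|_{H^s}^2+\epsilon^2+o(1),\\
\|v_j(T)\|_{H^s}^2&\ge\|v_{j-1}(T)\|_{H^s}^2+A^2\epsilon^2-o(1).
\end{align*}
We perform $J$ steps, choosing $N=N_j$ large at each one. Since $J\epsilon^2<\delta^2$ and $A^2J\epsilon^2>R^2$, the solution $u=v_J$ has the required properties. \qed

\underline{Proof of Theorem \ref{th:generic}.} We follow the Baire argument of \cite{Hani}. For $R\in\mathbb N$, let $B_R$ be the set of data with $T_+=\infty$ and $\sup_{t\ge0}\|u(t)\|_{H^s}\le R$.

Suppose that the closure of $B_R$ contains an open ball. This ball contains a point $v(0)\in B_R$, and with it the $\delta$-neighborhood of $v(0)$ for some $\delta>0$. By Theorem \ref{th:instab}, the ball contains a datum for which $T_+>T$ and $\|u(T)\|_{H^s}>R$. By Lemma \ref{lem:stab} these two conditions persist in a neighborhood of that datum, which is therefore disjoint from $B_R$. This is a contradiction. So each $B_R$ is nowhere dense, and the complement $\mathcal G$ of $\bigcup_RB_R$ is residual. A global solution starting in $\mathcal G$ is continuous and unbounded in $H^s$, so it satisfies \eqref{eq:unbounded}.

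Finally, let $d=3$ and $\mu=1$. Smooth data give global smooth solutions \cite{B93}, and these lie in $Y^s$ on compact intervals. Hence the open sets $\{T_+>n\}$, $n\in\mathbb N$, are dense. Intersecting $\mathcal G$ with all of them removes the first alternative. \qed

\end{document}
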